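\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gd}{G^{\diamond}}

\title{Baxter's formulas for the discontinuous Potts transition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove Baxter's formulas for the jump of the magnetisation and for the latent heat of the planar Potts model with $q>4$ states, and his formula for the spontaneous staggered polarisation of the six-vertex model. They hold for every real $q>4$, on every doubly periodic isoradial graph. To obtain the magnetisation we sum an inclusion--exclusion series over interfaces in closed form. This also shows that the number of finite clusters surrounding a vertex is distributed as a sum of independent Bernoulli variables.
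\end{abstract}

\section{Introduction}

Let $q>4$, and define $\lambda>0$ and $y\in(0,1)$ by $\sqrt q=2\cosh\lambda$ and $y=\ee^{-2\lambda}$. We prove that at the critical temperature the spontaneous magnetisation of the $q$-state Potts model on $\Z^2$ jumps from $0$ to
\begin{equation}\label{mag}
\prod_{n\ge1}\frac{1-y^{2n-1}}{1+y^{2n}} .
\end{equation}
This is the value predicted by Baxter \cite{Ba82} in 1982. The same argument establishes his two formulas of 1973, for the latent heat and for the polarisation of the six-vertex model.

\subsection{Background and motivation}

The Potts model on $\Z^2$ gives each vertex one of $q$ colours, and rewards every monochromatic edge by a factor $\ee^\beta$. It is usually studied through the \emph{random-cluster model}, a dependent bond percolation that makes sense for all real $q\ge1$. The spontaneous magnetisation equals the probability $\theta$ that a given vertex lies in an infinite cluster under the wired random-cluster measure.

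Baxter \cite{Ba73P} predicted that the phase transition is discontinuous exactly when $q>4$, and he went on to compute the size of the discontinuity. His starting point was the formula
\begin{equation}\label{pol}
P_0=\prod_{n\ge1}\tanh^2(n\lambda)
\end{equation}
for the spontaneous staggered polarisation of the antiferroelectric six-vertex model \cite{Ba73F}. From it he obtained the latent heat per vertex of the Potts model,
\begin{equation}\label{heat}
2\Big(1+\frac1{\sqrt q}\Big)\tanh\frac\lambda2\,\prod_{n\ge1}\tanh^2(n\lambda).
\end{equation}
He later derived \eqref{mag}, for the square, triangular and hexagonal lattices alike \cite{Ba82}. These values have become standard benchmarks for simulations of first-order transitions. Their derivations rest on assumptions about the infinite-volume behaviour of the Bethe ansatz or of corner transfer matrices.

The qualitative prediction is now a theorem. Discontinuity for large $q$ was proved by Koteck\'y \& Shlosman \cite{KS}. Beffara \& Duminil-Copin \cite{BD} located the critical point, and Duminil-Copin, Sidoravicius \& Tassion \cite{DST} proved continuity for $1\le q\le 4$. Duminil-Copin, Gagnebin, Harel, Manolescu \& Tassion \cite{DGHMT} proved discontinuity for all $q>4$ and computed the correlation length. A short proof of discontinuity was then found by Ray \& Spinka \cite{RS}. Duminil-Copin, Li \& Manolescu \cite{DLM} treated isoradial graphs, and Glazman \& Peled \cite{GlP} described the Gibbs states of the antiferroelectric six-vertex model.

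These works show that the three quantities above are positive, but do not give their values. The number $P_0$ also arises as the limit of a matrix element between the two lowest states of the XXZ chain \cite{IKMT}, a computation whose analytic input, the condensation of the Bethe roots, was proved by Kozlowski \cite{Ko}. We know of no earlier proof of \eqref{mag} or \eqref{heat}, nor of one that identifies \eqref{pol} with the polarisation of a Gibbs state.

\subsection{Summary of results}

The following hold for every real $q>4$, on every doubly periodic isoradial graph with its critical weights. This class includes the square, rectangular, triangular and hexagonal lattices.
\begin{enumerate}[(i)]
\item The wired percolation density is given by \eqref{mag} at every vertex (Theorem~\ref{thm mag}).
\item Under the wired measure, the number of finite primal clusters that contain or surround a given vertex is distributed as a sum of independent Bernoulli variables, whose parameters depend on $q$ only (Theorem~\ref{thm series}).
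\item The six-vertex height at any site has a discrete Gaussian law, and the polarisation is given by \eqref{pol} (Theorem~\ref{thm height} and Corollary~\ref{cor pol}).
\item The probability that an edge is open jumps by an explicit multiple of $P_0$. On $\Z^2$ this gives \eqref{heat} (Theorem~\ref{thm heat}).
\end{enumerate}
We also determine how these quantities vanish as $q\downarrow4$ (Corollary~\ref{cor four}).

\subsection{Proof ideas}

Our expression for $\theta$ resembles the exact form of Peierls' argument due to Georgakopoulos \& Panagiotis \cite{GP}. A vertex lies in a finite cluster precisely when some interface surrounds it, so inclusion--exclusion gives
\begin{equation}\label{peierls}
\theta=\sum_M(-1)^{|M|}\,\PP(M\text{ occurs}),
\end{equation}
where $M$ ranges over finite sets of interfaces around the vertex. They let the edge parameter become complex in this series, and deduce that $\theta$ is analytic for supercritical Bernoulli percolation. (See \cite{DG} for analyticity in the random-cluster model.) We also move \eqref{peierls} into the complex plane, but in another variable. We keep the measure fixed, and replace the weight $-1$ of an interface by $w-1$. This defines a function $\Phi(w)$ with $\Phi(0)=\theta$, which we determine completely.

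To do so, orient every interface at random, and let a height function step up or down accordingly. This is the coupling of Baxter, Kelland \& Wu \cite{BKW}, and it produces the six-vertex model. The height $h(x)$ is a biased random walk that starts at $0$ and takes one step for each interface around $x$. Its generating function is thus $\Phi$ after a change of variable. Whatever the number of steps,
\begin{equation}\label{refl0}
\PP(h(x)=k)=\ee^{2\lambda k}\,\PP(h(x)=-k).
\end{equation}
The same height function can be built from a second family of interfaces, distributed according to the free measure. This time the walk starts at $1$ and has the opposite bias, so
\begin{equation}\label{refl1}
\PP(h(x)=1-k)=\ee^{2\lambda k}\,\PP(h(x)=1+k).
\end{equation}
The reflections in $0$ and in $1$ generate the translation by $2$. Hence \eqref{refl0} and \eqref{refl1} determine the law of $h(x)$. It follows that $\Phi$ is entire and is given by a theta function. Its value at $0$ is \eqref{mag}.

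The coupling was used with both biases in \cite{GlP,RS}. On the square lattice, the fact that the two constructions give the same height function (Theorem~\ref{thm same}) is essentially contained in \cite{GlP}. We prove it for all periodic isoradial graphs, by combining positive association with non-coexistence in the manner of Sheffield \cite{Sh}. The new point is that this coincidence solves for the one-point law, and thereby sums \eqref{peierls}. The resulting law of the height agrees with the corner transfer matrix prediction of Forrester \cite{Fo}. We use the discontinuity of the transition as an input, but make no other appeal to integrability.

\section{The setup}

\subsection{Isoradial graphs}

A plane graph $G=(V,E)$ is \emph{isoradial} if each face is inscribed in a circle of radius $1$ whose centre lies inside that face. We place the vertices of the dual $G^*=(V^*,E^*)$ at these centres. Throughout, $G$ is infinite, isoradial, and invariant under a rank-two lattice of translations. The words \emph{periodic} and \emph{ergodic} refer to this lattice.

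Given $e\in E$, we always write $u,v$ for its endpoints, and $f,g$ for those of the dual edge $e^*$. These four points span the \emph{rhombus} of $e$. The sides of all rhombi form a bipartite graph $\Gd$ on $V\cup V^*$, whose vertices we call \emph{sites}. Let $\pi\alpha_e$ be the angle of the rhombus at $f$ and $g$. Then
\begin{equation}\label{angles}
\sum_{e:\,f\in e^*}\alpha_e=2\quad(f\in V^*),\qquad \sum_{e:\,v\in e}(1-\alpha_e)=2\quad(v\in V).
\end{equation}
The graph $G^*$ is again periodic and isoradial, with $\alpha_{e^*}=1-\alpha_e$. We put
\[
a_e=\sinh(\lambda(1-\alpha_e)),\qquad b_e=\sinh(\lambda\alpha_e),\qquad c=\sinh\lambda .
\]
Then $a_e,b_e<c$, and for both choices of sign
\begin{equation}\label{abc}
a_e\ee^{\pm\lambda\alpha_e}+b_e\ee^{\mp\lambda(1-\alpha_e)}=c .
\end{equation}

A \emph{domain} is a finite set $F\subset E$ such that the rhombi of $E\setminus F$ are connected through shared sides. An example is the set of edges strictly inside a cycle of $G$. The edges outside a domain span a connected subgraph of $G$, and their duals span a connected subgraph of $G^*$. A site is \emph{interior} if all rhombi containing it belong to $F$. We write $F\to E$ for a limit along any sequence of domains that eventually contains each edge.

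\subsection{The random-cluster model}

A configuration $\omega\in\{0,1\}^E$ declares each edge open ($1$) or closed ($0$). In the dual configuration $\omega^*$, the edge $e^*$ is open exactly when $e$ is closed. The critical \emph{wired} measure $\phi^1_F$ lives on configurations that are open outside $F$, and has weights proportional to
\[
q^{k(\omega)}\prod_{e\in F}\big(\sqrt q\,a_e/b_e\big)^{\omega(e)},
\]
where $k(\omega)$ is the number of finite components of $(V,\omega)$. For $\alpha_e=1/2,\ 2/3,\ 1/3$ these are the critical weights of the square, triangular and hexagonal lattices. The \emph{free} measure is defined likewise, with all edges outside $F$ closed and $k$ counting the components that meet $F$.

We use the following standard facts \cite[Chapters 4 and 6]{Gr}. As $F\to E$ the two measures converge to periodic ergodic measures $\phi^1$ and $\phi^0$. Each $\phi^1_F$ stochastically dominates $\phi^1$. If $\omega$ has law $\phi^1$, then $\omega^*$ has the free law of $G^*$, and similarly with free and wired exchanged.

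\subsection{The six-vertex model}

A \emph{height function} is a map $h:V\cup V^*\to\Z$ that is even on $V$, odd on $V^*$, and changes by $\pm1$ along each edge of $\Gd$. On every rhombus, $h(u)=h(v)$ or $h(f)=h(g)$. The rhombus receives the weight
\begin{equation}\label{weight}
w_e(h)=c\,(a_e/c)^{|h(f)-h(g)|/2}\,(b_e/c)^{|h(u)-h(v)|/2}\ \in\{a_e,b_e,c\}.
\end{equation}
The measure $\mu_F$ with \emph{flat} boundary conditions is proportional to $\prod_{e\in F}w_e(h)$, on height functions that take the values $0$ and $1$ at all non-interior sites.

When $G$ is a rectangular lattice this is the usual six-vertex model on the square lattice, and every triple of weights with $a+b<c$ arises in this way up to a common factor. The arrows of that model record the differences $h(f)-h(v)=\pm1$ along edges of $\Gd$. The \emph{spontaneous staggered polarisation} is the limit of the $\mu_F$-expectation of such a difference.

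\section{Definitions and preliminaries}

\subsection{Clusters and interfaces}\label{sec clusters}

A \emph{cluster} is a component of $\omega$ (\emph{primal}) or of $\omega^*$ (\emph{dual}). We recall the usual consequences of planar duality.

Let $C$ be a finite cluster, viewed as a plane graph. In each face of $C$, the sites that are $\Gd$-adjacent to $C$ belong to a single cluster, of the opposite type. For the unbounded face this cluster is the \emph{parent} of $C$. For the bounded faces these clusters are the \emph{children} of $C$, and they are exactly the clusters whose parent is $C$. By Euler's formula,
\begin{equation}\label{euler}
\chi(C):=|V(C)|-|E(C)|=1-\#\{\text{children of }C\}.
\end{equation}

Let $K(C)$ be the finite set of sites lying in $C$ or in its bounded faces. It is the union of $C$ and its descendants. Every edge of $\Gd$ that leaves $K(C)$ joins $C$ to its parent. The set of these edges is the \emph{interface} of $C$, and it \emph{surrounds} the sites of $K(C)$. Let $N(x)$ be the number of interfaces surrounding the site $x$.

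The \emph{chain} of $x$ is the sequence $C_0,C_1,\dots$ in which $C_0$ is the cluster of $x$ and $C_{n+1}$ is the parent of $C_n$. It stops if it reaches an infinite cluster, which then is $C_{N(x)}$. If $C_n$ is finite, then $K(C_n)$ contains the ball of radius $n$ around $x$ in $\Gd$. In particular, all chains stop as soon as there is an infinite cluster.

\subsection{Discontinuity of the transition}

\begin{theorem}[{\cite[Theorem 1.2]{DLM}}; \cite{DGHMT} for $\Z^2$]\label{thm disc}
For $q>4$ and every doubly periodic isoradial graph, there is almost surely an infinite primal cluster under $\phi^1$, and almost surely none under $\phi^0$.
\end{theorem}

Applying the second statement to $G^*$, we see that all dual clusters are finite under $\phi^1$. Every finite set is then surrounded by an open cycle. Hence the infinite cluster is unique, and it contains cycles around every finite set.

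\subsection{Positive association and non-coexistence}

A measure is \emph{positively associated} if bounded increasing functions are non-negatively correlated under it. By the FKG inequality \cite{FKG}, a positive measure $m$ on a finite distributive lattice has this property if
\[
m(h\vee h')\,m(h\wedge h')\ge m(h)\,m(h')\qquad\text{for all }h,h'.
\]
The property is preserved by local limits, independent products and increasing maps.

\begin{theorem}[Sheffield \cite{Sh}; {\cite[Theorem 1.5]{DRT}}]\label{thm coex}
On a locally finite, doubly periodic plane graph, there is no periodic, positively associated bond percolation in which, almost surely, both the configuration and its dual have exactly one infinite component.
\end{theorem}

\section{The basic technique}

\subsection{The interface series}

A \emph{multi-interface} of a site $x$ is a finite, possibly empty, set $M$ of possible interfaces surrounding $x$. It \emph{occurs} if each of its members is the interface of a cluster. Exactly $\binom{N(x)}j$ multi-interfaces of size $j$ occur, so
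\begin{equation}\label{Phi}
\Phi_x(w):=\sum_M(w-1)^{|M|}\,\phi^1(M\text{ occurs})=\phi^1\big[w^{N(x)}\big].
\end{equation}
The series converges absolutely whenever $\phi^1[(1+|w-1|)^{N(x)}]<\infty$, and we will see that this holds for all $w\in\C$. Since $N(v)=0$ means that $v$ lies in the infinite cluster, $\Phi_v(0)=\phi^1(v\leftrightarrow\infty)$.

\subsection{Heights from interfaces}

This subsection and the next set up the coupling of \cite{BKW} in the form we need. A pair $(\omega,h)$ is \emph{compatible} if $h$ is a height function that is constant on every cluster. We can then speak of the height of a cluster, or of an open edge of $\omega$ or $\omega^*$. The \emph{increment} of a finite cluster $C$ is
\[
\eps(C)=h(C)-h(\text{parent of }C)\in\{-1,1\}.
\]
Put $s_e=\frac12\big(h(f)+h(g)-h(u)-h(v)\big)$. This equals $\pm1$ if $h$ is constant on both diagonals of the rhombus, and $0$ otherwise. For a sign $\sigma\in\{+,-\}$ and a compatible pair, let
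\[
W^\sigma_e(\omega,h)=
\begin{cases}
a_e\exp(\sigma\lambda\alpha_es_e)&\text{if $e$ is open},\\
b_e\exp(-\sigma\lambda(1-\alpha_e)s_e)&\text{if $e$ is closed}.
\end{cases}
\]
A measure on compatible pairs is \emph{$\sigma$-Gibbs} if the conditional law of any finite set of edge states and heights, given all the others, is proportional to the product of the factors $W^\sigma_e$ involving them. Gibbs measures on height functions are defined in the same way from the $w_e$.

By \eqref{abc}, the sum of $W^\sigma_e$ over the states of $e$ that are compatible with $h$ equals $w_e(h)$, \emph{for either sign}. This immediately gives the following.

\begin{lemma}\label{lem marg}
A measure on compatible pairs is $\sigma$-Gibbs if and only if $h$ is Gibbs and, given $h$, the edges take their compatible states independently, with probabilities $W_e^\sigma/w_e$. \qed
\end{lemma}

To sum over the heights instead, we rearrange the weights.

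\begin{lemma}\label{lem formal}
If two compatible pairs differ in finitely many places, then the ratio of their weights $\prod_eW_e^\sigma$ equals the ratio of the values of the formal expression
\[
\prod_{e\text{ open}}a_e\prod_{e\text{ closed}}b_e\ \exp\Big(\sigma\lambda\Big[\sum_xh(x)-\sum_dh(d)\Big]\Big).
\]
Here $x$ ranges over sites, and $d$ over the open edges of $\omega$ and of $\omega^*$.
\end{lemma}
\begin{proof}
Let $d$ be the open one of $e$ and $e^*$. In both cases, the exponent in $W^\sigma_e$ is $\sigma\lambda$ times
\[
\alpha_e\frac{h(f)+h(g)}2+(1-\alpha_e)\frac{h(u)+h(v)}2-h(d).
\]
When we sum over $e$, the first two terms contribute each $h(x)$ with coefficient $1$, by \eqref{angles}.
\end{proof}

A finite cluster $C$ contributes $\chi(C)h(C)$ to the square bracket.

\begin{lemma}\label{lem incr}
Under any $\sigma$-Gibbs measure, given $\omega$ and the heights of the infinite clusters, the increments of the finite clusters are independent, and each equals $1$ with probability $\ee^{\sigma\lambda}/\sqrt q$.
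\end{lemma}
\begin{proof}
Suppose that $C$ is a finite cluster with $\eps(C)=-1$, and add $2$ to the heights on $K(C)$. The new pair is compatible and has $\eps(C)=1$. The configuration $\omega$, the other increments, and the heights of infinite clusters are unchanged, and the operation is invertible. By \eqref{euler}, the values $\chi(D)$ of the clusters $D$ in $K(C)$ sum to $1$. So by Lemma~\ref{lem formal} the weight is multiplied by $\ee^{2\sigma\lambda}$. Given all the unchanged data, the odds of $\eps(C)=1$ against $\eps(C)=-1$ are therefore $\ee^{\sigma\lambda}:\ee^{-\sigma\lambda}$.
\end{proof}

\subsection{The wired and free couplings}

We define a measure $\PP^+$ as follows. Sample $\omega$ from $\phi^1$, and give its infinite cluster height $0$. Give the finite clusters independent increments, equal to $1$ with probability $\ee^\lambda/\sqrt q$. All chains stop, so this determines $h$. The measure $\PP^+$ is periodic and ergodic, being an equivariant function of $\omega$ and of independent labels on the sites.

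Given a domain $F$, call a site \emph{unpinned} if it is an interior site in $V$, or a site in $V^*$ lying on a rhombus of $F$. Consider the compatible pairs in which all edges outside $F$ are open and all other sites have height $0$ or $1$. Let $\PP_F^+$ be the measure on these finitely many pairs that is proportional to the product of the non-constant factors $W^+_e$.

\begin{proposition}\label{prop wired}
\begin{enumerate}[(a)]
\item $\PP^+_F\to\PP^+$ locally as $F\to E$, and $\PP^+$ is $+$-Gibbs.
\item The law of $h$ is positively associated under $\PP_F^+$ and under $\PP^+$.
\item $\PP^+$ is the only $+$-Gibbs measure under which every finite set is almost surely surrounded by an open primal cycle of height $0$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) Under $\PP^+_F$, the pinned sites of $V$ lie in the unique infinite cluster, which has height $0$. The pinned sites of $V^*$ are singleton clusters. Up to a constant, the square bracket in Lemma~\ref{lem formal} is therefore $\sum_C\chi(C)h(C)$, summed over the clusters that consist of unpinned sites. By \eqref{euler} this equals $\sum_C\eps(C)$.

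These increments can be chosen freely, and they determine $h$. So given $\omega$ they are independent, with the same law as under $\PP^+$. Summing over them gives a factor $(\sqrt q)^{k+k^*}$, where $k$ and $k^*$ count the primal and the dual clusters of unpinned sites. Opening an edge either lowers $k$ by one or raises $k^*$ by one, and not both. Thus $k^*-k-\sum_{e\in F}\omega(e)$ is constant, and $\omega$ has law $\phi^1_F$.

Now couple $\omega_F\sim\phi^1_F$ and $\omega\sim\phi^1$ so that $\omega_F\ge\omega$. The two agree on any fixed finite set with probability tending to $1$. Fix a finite window, and let $\Gamma$ be a cycle around it in the infinite cluster of $\omega$. Then $\Gamma$ also lies in the infinite cluster of $\omega_F$. With probability tending to $1$ the two configurations agree inside $\Gamma$. In that case we can use the same increments there, and the heights agree as well. This proves the convergence. The Gibbs property passes to local limits.

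(b) The height functions with the given pinned values form a finite distributive lattice under pointwise maximum and minimum. Under $\PP^+_F$ the weight of $h$ is $\prod_{e\in F}w_e(h)$ times the exponential of a linear function of $h$, which comes from the open edges outside $F$. The function $-|i-j|$ is supermodular and $a_e,b_e<c$, so \eqref{weight} shows that the FKG inequality applies. The claim for $\PP^+$ follows from (a).

(c) Take such a measure. Fix a large ball $B$, and then a ball $B'$ so large that, with probability close to $1$, it contains an open cycle of height $0$ surrounding $B$. Let $\Gamma$ be the outermost such cycle. The event that $\Gamma$ is a given cycle depends only on the variables on and outside that cycle. Condition on these variables.

For an edge $e$ of $\Gamma$, the factor $W_e^+$ is the product of a function of the inner dual height and a function of the outer one. Hence the conditional law inside $\Gamma$ is that of $\PP^+_F$, where $F$ is the set of edges strictly inside $\Gamma$. Letting $B$ grow and applying (a) identifies the measure.
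\end{proof}

The map $(\omega,h)\mapsto(\omega^*,1-h)$ takes compatible pairs on $G$ to compatible pairs on $G^*$. It preserves $s_e$, exchanges $a_e$ with $b_e$, and exchanges $\alpha_e$ with $1-\alpha_e$. So it turns the weights $W^-$ of $G$ into the weights $W^+$ of $G^*$. Let $\PP^-$ and $\PP^-_F$ be the pullbacks of the measures $\PP^+$ and $\PP^+_{F^*}$ of $G^*$.

Under $\PP^-$, the configuration has law $\phi^0$, the infinite dual cluster has height $1$, and the increments independently equal $-1$ with probability $\ee^\lambda/\sqrt q$. By Proposition~\ref{prop wired}(c),
\begin{equation}\label{unique}
\begin{minipage}{0.85\textwidth}
$\PP^-$ is the only $-$-Gibbs measure under which every finite set is almost surely surrounded by an open dual cycle of height $1$.
\end{minipage}
\end{equation}

\section{One height function, two families of interfaces}

The aim of this section is the following result.

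\begin{theorem}\label{thm same}
The height function has the same law under $\PP^+$ and $\PP^-$.
\end{theorem}

Sample $(\omega,h)$ from $\PP^+$, and let $(U_e)_{e\in E}$ be independent uniform variables on $[0,1]$. We define a second configuration $\omega'$ by opening $e$ if and only if
\[
h(u)=h(v)\qquad\text{and}\qquad U_e\le a_e\ee^{-\lambda\alpha_es_e}/w_e(h).
\]
By Lemma~\ref{lem marg}, the law $\QQ$ of $(\omega',h)$ is $-$-Gibbs. It is also periodic and ergodic. We will show that $\QQ=\PP^-$.

\begin{lemma}\label{lem root}
Almost surely, every infinite primal cluster of $\omega'$ has height $0$, and $\omega'$ has an infinite dual cluster of height $1$.
\end{lemma}
\begin{proof}
Every finite set is surrounded by an $\omega$-open cycle of height $0$. An infinite primal cluster of $\omega'$ shares a vertex with such a cycle, so it has height $0$. An infinite dual cluster of $\omega'$ crosses such a cycle, so it has height $\pm1$.

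Fix $f\in V^*$, and let $C_0,C_1,\dots$ be its chain in $\omega'$. We claim that the chain stops. If it does not, then Lemma~\ref{lem incr} and the law of large numbers give $h(C_n)\to+\infty$ almost surely. On the other hand, the infinite cluster of $\omega$ yields an infinite path in $\Gd$ along which $|h|\le1$. For large $n$ this path starts in $K(C_n)$, and it can leave $K(C_n)$ only from a site of $C_n$. So $|h(C_n)|\le1$, a contradiction.

Suppose that almost surely $\omega'$ has no infinite dual cluster of height $1$. Then the chain of $f$ ends at a cluster of height at most $0$. By Lemma~\ref{lem incr}, $h(f)$ is obtained from this height by adding independent $\pm1$ steps that are biased downwards. Therefore $h(f)>0$ has probability at most $1/2$.

But by the definition of $\PP^+$, the height $h(f)$ is the sum of an odd number of independent $\pm1$ steps that are biased upwards. So $h(f)>0$ has probability greater than $1/2$. This contradiction shows that the required cluster exists with positive probability, and hence almost surely by ergodicity.
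\end{proof}

It remains to exclude infinite primal clusters of $\omega'$. We compare $\omega'$ with a percolation that depends monotonically on $h$. Let $\zeta$ consist of the dual edges $e^*$ such that $h(f),h(g)\ge1$ and $e$ is not an $\omega'$-open edge of height $0$. Equivalently, $e^*\in\zeta$ if and only if
\begin{equation}\label{zeta}
\max(h(u),h(v))\ge2,\quad\text{or}\quad \min(h(f),h(g))\ge1\ \text{ and }\ U_e>a_e\ee^{-\lambda\alpha_e}/c .
\end{equation}
Let $\zeta^*=\{e\in E: e^*\notin\zeta\}$. Then $\zeta$ contains every open dual edge of $\omega'$ of height $1$, and $\zeta^*$ contains every open primal edge of $\omega'$ of height $0$.

\begin{lemma}\label{lem BK}
Almost surely, each of $\zeta$ and $\zeta^*$ has at most one infinite component.
\end{lemma}
\begin{proof}
We apply the argument of Burton \& Keane \cite{BK}, for which we need a substitute for finite energy. Let $\Gamma$ be a cycle of $G$ on which $h=0$. Almost surely, such cycles surround every finite set. Give all sites strictly inside $\Gamma$ the heights $0$ and $1$, and change $\omega'$ in one of two ways.
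\begin{itemize}
\item Close all edges strictly inside $\Gamma$, and open each edge $e$ of $\Gamma$ with $e^*\notin\zeta$. The remaining edges of $\Gamma$ are closed and have height $1$ on both sides, and we leave them closed. This adds to $\zeta$ the duals of all edges strictly inside $\Gamma$, and makes no other change to $\zeta$.
\item Open all edges on or inside $\Gamma$. This adds these edges to $\zeta^*$, and makes no other change to $\zeta^*$.
\end{itemize}
Both operations alter finitely many variables and produce compatible pairs. Since $\QQ$ is $-$-Gibbs, for fixed $\Gamma$ they map events of positive probability to events of positive probability.

Let $\eta$ be $\zeta$ or $\zeta^*$. By ergodicity, its number $n$ of infinite components is almost surely constant. Suppose that $2\le n<\infty$. There is a cycle $\Gamma$ such that, with positive probability, $h=0$ on $\Gamma$ and two infinite components have a vertex inside $\Gamma$. The corresponding operation merges them and lowers $n$, which is impossible.

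If $n=\infty$, we do the same with three components. This gives a fixed finite set $D$ of sites for which the following has positive probability: $D$ spans a connected subgraph of $\eta$, and deleting $D$ from its component leaves at least three infinite components. Choose a rank-two sublattice whose translates of $D$ are disjoint. In a ball of radius $R$, the expected number of translates with this property is of order $R^2$. The counting argument of \cite{BK} bounds their number by $O(R)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm same}]
By \eqref{zeta}, $\zeta$ is an increasing function of $(h,U)$. So it is positively associated, by Proposition~\ref{prop wired}(b). It is also periodic and ergodic. By Lemmas~\ref{lem root} and~\ref{lem BK}, it almost surely has exactly one infinite component. Theorem~\ref{thm coex} and Lemma~\ref{lem BK} now show that $\zeta^*$ almost surely has none.

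An infinite primal cluster of $\omega'$ would have height $0$, and so would be contained in $\zeta^*$. Hence there is none, and every finite set is surrounded by an open dual cycle of $\omega'$. If the set includes a site of the infinite dual cluster of height $1$, then the cycle meets that cluster and has height $1$. Thus $\QQ=\PP^-$ by \eqref{unique}. By construction, $h$ has the same law under $\QQ$ and $\PP^+$.
\end{proof}

We write $\mu$ for the common law of $h$, and $\EE$ for its expectation.

\section{The polarisation of the six-vertex model}

Let $Z=\sum_{n\ge0}y^{n(n+1)/2}$.

\begin{theorem}\label{thm height}
We have $\mu_F\to\mu$ locally as $F\to E$. For every site $x$, and every integer $k$ that is even if $x\in V$ and odd if $x\in V^*$,
\[
\mu(h(x)=k)=\frac{y^{k(k-1)/2}}{Z}.
\]
\end{theorem}
\begin{proof}
Under $\PP^+_F$, each non-interior dual site is adjacent to a pinned primal site, so its height is at most $1$. The measure $\mu_F$ is the law of $h$ under $\PP^+_F$, conditioned on the increasing event that all these heights are at least $1$. By Proposition~\ref{prop wired}(b), $\mu_F$ dominates the law of $h$ under $\PP^+_F$. By duality, it is dominated by the law of $h$ under $\PP^-_F$. Both bounds converge to $\mu$, by Proposition~\ref{prop wired}(a) and Theorem~\ref{thm same}. Hence so does $\mu_F$.

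Under $\PP^+$ and given $\omega$, the height $h(x)$ is a sum of $N(x)$ independent steps, with odds $\ee^{2\lambda}:1$ in favour of $+1$. Reversing all steps gives \eqref{refl0}. The same argument applied to $1-h(x)$ under $\PP^-$ gives \eqref{refl1}. By Theorem~\ref{thm same}, both identities hold for $\mu$.

Put $r(k)=\ee^{\lambda k(k-1)}\mu(h(x)=k)$. The two identities say that
\[
r(k)=r(-k)\qquad\text{and}\qquad r(1-k)=r(1+k)\qquad(k\in\Z).
\]
So $r(k+2)=r(-k)=r(k)$, and $r$ is constant on the parity class of $h(x)$. As $k$ runs through either parity class, $k(k-1)/2$ takes each value $n(n+1)/2$ with $n\ge0$ exactly once. The constant is therefore $1/Z$.
\end{proof}

\begin{corollary}\label{cor pol}
For all $v\in V$ and $f\in V^*$,
\[
\EE[h(f)-h(v)]=\prod_{n\ge1}\tanh^2(n\lambda)=P_0 .
\]
In particular, the spontaneous staggered polarisation is given by \eqref{pol}.
\end{corollary}
\begin{proof}
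By Theorem~\ref{thm height}, the expectation is $Z^{-1}\sum_{k\in\Z}(-1)^{k+1}k\,y^{k(k-1)/2}$. We pair the terms $k=n+1$ and $k=-n$, and apply \eqref{jacobi} and \eqref{gauss1}:
\[
\EE[h(f)-h(v)]=\frac1Z\sum_{n\ge0}(-1)^n(2n+1)y^{n(n+1)/2}=\prod_{n\ge1}\Big(\frac{1-y^n}{1+y^n}\Big)^2 .
\]
Finally, $(1-y^n)/(1+y^n)=\tanh(n\lambda)$. For adjacent $v,f$ the difference $h(f)-h(v)$ is bounded, so its expectation under $\mu_F$ converges to this value.
\end{proof}

\section{The jump of the magnetisation}

In this section we sum the series \eqref{Phi} and deduce our main result.

\begin{theorem}\label{thm mag}
For every $q>4$, every doubly periodic isoradial graph, and every vertex $v$,
\[
\phi^1(v\leftrightarrow\infty)=\prod_{n\ge1}\frac{1-y^{2n-1}}{1+y^{2n}} .
\]
\end{theorem}

For integer $q$, the left-hand side is the spontaneous magnetisation of the critical Potts model, by the Edwards--Sokal coupling \cite{Gr}.

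\begin{lemma}\label{lem theta}
For every site $x$, the series \eqref{Phi} converges absolutely on $\C$ and defines an entire function. For all $t\in\C\setminus\{0\}$,
\begin{equation}\label{theta}
\Phi_x\Big(\frac{t+t^{-1}}{\sqrt q}\Big)=\frac1Z\sum_k\ee^{-\lambda k^2}t^k,
\end{equation}
where $k$ ranges over the even integers if $x\in V$, and over the odd integers if $x\in V^*$.
\end{lemma}
\begin{proof}
First let $t>0$. Under $\PP^+$, an increment $\eps$ has the property that $(t\ee^{-\lambda})^\eps$ has mean $(t+t^{-1})/\sqrt q$. Conditioning on $\omega$, and noting that all terms are positive, we obtain
\[
\phi^1\Big[\Big(\frac{t+t^{-1}}{\sqrt q}\Big)^{N(x)}\Big]=\EE\big[(t\ee^{-\lambda})^{h(x)}\big]=\frac1Z\sum_k\ee^{-\lambda k^2}t^k ,
\]
where the last equality is Theorem~\ref{thm height}. The right-hand side is finite for all $t>0$. So $N(x)$ has all exponential moments, which gives the absolute convergence and shows that $\Phi_x$ is entire. Both sides of \eqref{theta} are holomorphic on $\C\setminus\{0\}$ and they agree for $t>0$, so they agree everywhere.
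\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm mag}]
Take $t=i$ in \eqref{theta}. This gives
\begin{equation}\label{ratio}
\phi^1(v\leftrightarrow\infty)=\Phi_v(0)=\frac1Z\sum_{m\in\Z}(-1)^my^{2m^2}.
\end{equation}
By \eqref{gauss2} the sum equals $\prod_n(1-y^{2n})/(1+y^{2n})$. By \eqref{gauss1} we have $Z=\prod_n(1-y^{2n})/(1-y^{2n-1})$.
\end{proof}

Lemma~\ref{lem theta} determines the whole law of $N(x)$. For $j\ge1$ let
\[
\gamma_j=\frac{\cosh^2\lambda}{\cosh^2\lambda+\sinh^2(2j\lambda)} .
\]

\begin{theorem}\label{thm series}
For $v\in V$, $f\in V^*$ and $w\in\C$,
\[
\Phi_v(w)=\prod_{j\text{ odd}}(1-\gamma_j+\gamma_jw^2),\qquad
\Phi_f(w)=w\prod_{j\text{ even}}(1-\gamma_j+\gamma_jw^2).
\]
In particular, under $\phi^1$ the number of finite primal clusters that contain or surround $v$ is distributed as a sum of independent Bernoulli variables with parameters $\gamma_1,\gamma_3,\gamma_5,\dots$
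\end{theorem}
\begin{proof}
Put $\rho=\ee^{-4\lambda}$ and $w=(t+t^{-1})/\sqrt q$. By the triple product identity \eqref{triple}, the right-hand side of \eqref{theta} is a constant multiple of
\[
\prod_{j\text{ odd}}(1+\rho^jt^2)(1+\rho^jt^{-2})\quad\text{or}\quad
(t+t^{-1})\prod_{j\text{ even}}(1+\rho^jt^2)(1+\rho^jt^{-2}),
\]
for $x=v$ and $x=f$ respectively. Moreover,
\[
(1+\rho^jt^2)(1+\rho^jt^{-2})=4\rho^j\big(\sinh^2(2j\lambda)+w^2\cosh^2\lambda\big).
\]
The constants are fixed by $\Phi_x(1)=1$. The chain of $v$ alternates between primal and dual clusters and ends at a primal one, so it contains $N(v)/2$ finite primal clusters.
\end{proof}

\section{The latent heat}

\begin{theorem}\label{thm heat}
For every edge $e$,
\[
\phi^1(e\text{ is open})-\phi^0(e\text{ is open})=\frac{2\sinh(\lambda\alpha_e)\sinh(\lambda(1-\alpha_e))}{\sinh\lambda}\,P_0 .
\]
On the square lattice, $e$ is open with probability $\frac12\big(1+P_0\tanh\frac\lambda2\big)$ under $\phi^1$, and $\frac12\big(1-P_0\tanh\frac\lambda2\big)$ under $\phi^0$. The latent heat of the Potts model on $\Z^2$ is given by \eqref{heat}.
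\end{theorem}
\begin{proof}
By Theorem~\ref{thm same}, we may compare $\PP^+$ and $\PP^-$ conditionally on $h$. If $s_e=0$, then $h$ determines the state of $e$. If $s_e=\pm1$, then by Lemma~\ref{lem marg} the edge is open with conditional probability $a_e\ee^{\sigma\lambda\alpha_es_e}/c$ under $\PP^\sigma$. In all cases the two conditional probabilities differ by $2a_eb_es_e/c$. Corollary~\ref{cor pol} gives $\EE[s_e]=P_0$, which proves the first claim.

On the square lattice $\alpha_e=1/2$, so $2a_eb_e/c=\tanh(\lambda/2)$, and the two probabilities sum to $1$ by self-duality.

By the Edwards--Sokal coupling, an edge is monochromatic with probability $\phi^1(e\text{ is open})/p_c$ in the ordered critical Potts states, where $p_c=\sqrt q/(1+\sqrt q)$. In the disordered critical state, the same holds with $\phi^0$. The latent heat per vertex is twice the difference of these two probabilities, since there are two edges per vertex.
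\end{proof}

For example, when $q=10$ the magnetisation jumps by $0.8571\ldots$ and the latent heat is $0.6960\ldots$

\section{The limit $q\downarrow4$}

\begin{corollary}\label{cor four}
As $q\downarrow4$, the jump of the magnetisation, and the latent heat on $\Z^2$, are asymptotic respectively to
\[
2\exp\Big(-\frac{\pi^2}{8\sqrt{q-4}}\Big)\qquad\text{and}\qquad 3\pi\exp\Big(-\frac{\pi^2}{2\sqrt{q-4}}\Big).
\]
\end{corollary}
\begin{proof}
By Poisson summation, as $\tau\downarrow0$,
\[
\sum_{m\in\Z}(-1)^m\ee^{-\tau m^2}\sim2\sqrt{\pi/\tau}\;\ee^{-\pi^2/(4\tau)} .
\]
Also $Z=\ee^{\lambda/4}\sum_m\ee^{-4\lambda(m-1/4)^2}\sim\sqrt{\pi/(4\lambda)}$. So \eqref{ratio} is asymptotic to $2\ee^{-\pi^2/(16\lambda)}$. By \eqref{gauss2},
\[
P_0=\Big(\sum_{m\in\Z}(-1)^m\ee^{-2\lambda m^2}\Big)^2\sim\frac{2\pi}\lambda\,\ee^{-\pi^2/(4\lambda)} .
\]
Insert this into \eqref{heat}. Finally, $\sqrt{q-4}=2\sinh\lambda$ gives $1/\lambda=2/\sqrt{q-4}+o(1)$.
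\end{proof}

\noindent\textit{Remark.} The correlation length $\xi$ of the free critical measure on $\Z^2$ is of order $\exp(\pi^2/\sqrt{q-4})$ \cite{DGHMT}. Thus the two jumps are of order $\xi^{-1/8}$ and $\xi^{-1/2}$. These are the magnetic and thermal scaling dimensions associated with the critical $4$-state model.

\section{Appendix: theta function identities}

We have used four classical identities, which can be found in \cite[Chapter XIX]{HW}. For $0<\rho<1$ and $z\in\C\setminus\{0\}$,
\begin{align}
\sum_{m\in\Z}\rho^{m^2}z^m&=\prod_{n\ge1}(1-\rho^{2n})(1+\rho^{2n-1}z)(1+\rho^{2n-1}z^{-1}),\label{triple}\\
\sum_{n\ge0}\rho^{n(n+1)/2}&=\prod_{n\ge1}\frac{1-\rho^{2n}}{1-\rho^{2n-1}}=\prod_{n\ge1}(1-\rho^n)(1+\rho^n)^2,\label{gauss1}\\
\sum_{m\in\Z}(-1)^m\rho^{m^2}&=\prod_{n\ge1}\frac{1-\rho^n}{1+\rho^n},\label{gauss2}\\
\sum_{n\ge0}(-1)^n(2n+1)\rho^{n(n+1)/2}&=\prod_{n\ge1}(1-\rho^n)^3.\label{jacobi}
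\end{align}

\end{document}
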